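\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,bm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\DeclareMathOperator{\dist}{dist}

\title{Vector-valued rough maximal operators, rough singular integrals\\
and the weak type $(1,1)$ below $L\log L$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that in the plane the rough maximal operator $M_\Omega$ is of weak type
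$(1,1)$ whenever $\Omega\in L(\log L)^\alpha$ for some $\alpha>1/3$. The same holds for its
$\ell^q$-valued extensions, $q\ge2$. We also prove that the rough singular integral
$T_\Omega$ is of weak type $(1,1)$ whenever $\Omega$ is odd and belongs to
$L(\log L)^\alpha$ for some $\alpha>1/2$. Both results go below the condition
$\Omega\in L\log L$, obtained by Christ and Rubio de Francia in 1988. The proofs rely on a
stopping time which depends on both the position and the direction.
\end{abstract}

\setcounter{tocdepth}{1}
\renewcommand*\contentsname{Summary}
\tableofcontents

\section{Introduction and main results}

We recall that a function $\Omega\in L^1(\Sph^{n-1})$, extended to $\R^n\setminus\{0\}$ as a
homogeneous function of degree zero, defines the rough maximal operator
\[
M_\Omega f(x)=\sup_{r>0}\frac1{r^n}\int_{|y|<r}|\Omega(y)|\,|f(x-y)|\,dy
\]
and, if it has mean zero, the rough singular integral
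\[
T_\Omega f(x)=\mathrm{p.v.}\int_{\R^n}\frac{\Omega(y)}{|y|^n}f(x-y)\,dy .
\]
By the method of rotations of A.\,P. Calder\'on and A. Zygmund \cite{CZ}, $M_\Omega$ is bounded
on $L^p$, $1<p<\infty$, for every integrable $\Omega$, and so is $T_\Omega$ if $\Omega$ is odd.
The method says nothing at $p=1$, since $L^{1,\infty}$ is not normable. Whether these two
operators are of weak type $(1,1)$ is a classical open problem, usually attributed to
Calder\'on and Zygmund and to E.\,M. Stein (see \cite{St,GS}).

The first general results were obtained in the plane, for $\Omega\in L^q$ with $q>1$, by
M. Christ \cite{C} for $M_\Omega$ and by S. Hofmann \cite{H} for $T_\Omega$. M. Christ and
J.\,L. Rubio de Francia \cite{CR} reached the condition $\Omega\in L\log L$, for $M_\Omega$ in all
dimensions and for $T_\Omega$ in the plane. A. Seeger \cite{Se} proved the estimate for
$T_\Omega$ in all dimensions, and T. Tao \cite{T} extended it to homogeneous groups. Outside
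$L\log L$ there are positive results under structural assumptions on $\Omega$ \cite{So,Hu,Sf},
and for radial $f$ \cite{SS}. To our knowledge no size condition weaker than $L\log L$ was known
to be sufficient, in any dimension $n\geq2$.

These endpoint estimates support the quantitative theory of rough operators. Seeger's argument
led to the sparse domination in \cite{CCDO}, from which M.\,E. Cejas, K. Li, C. P\'erez and
I.\,P. Rivera-R\'{\i}os \cite{CLPR} derived weighted estimates for vector-valued extensions of
$T_\Omega$ with $\Omega$ bounded. See \cite{LX,W} for recent work on maximal truncations.
The paper \cite{CLPR} was our starting point. One of the problems behind it, Muckenhoupt's
$C_p$ conjecture, has just been solved by A.\,K. Lerner and S. Ombrosi \cite{LO}. Here we
address the endpoint problem for rough operators, and we show that in the plane $L\log L$ is
not the threshold.

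\subsection{Estimates for vector-valued rough maximal operators}

Given $\bm f=\{f_k\}_{k=1}^\infty$, we write
\[
|\bm f|_q=\Big(\sum_k|f_k|^q\Big)^{1/q},\qquad
\overline{(M_\Omega)}_q\bm f=\Big(\sum_k(M_\Omega f_k)^q\Big)^{1/q}.
\]
We denote by $L(\log L)^\alpha$ the Orlicz space on $\Sph^1$ associated with
$t\log^\alpha(e+t)$. Our first result is the following.

\begin{thm}\label{ThmM}
Let $n=2$, $\alpha>\frac13$ and $\Omega\in L(\log L)^\alpha$. Then
\[
\|M_\Omega f\|_{L^{1,\infty}(\R^2)}\le c_\alpha\|\Omega\|_{L(\log L)^\alpha}\|f\|_{L^1(\R^2)} .
\]
More generally, for $2\le q<\infty$,
\[
\big\|\overline{(M_\Omega)}_q\bm f\big\|_{L^{1,\infty}(\R^2)}
\le c_\alpha\|\Omega\|_{L(\log L)^\alpha}\big\||\bm f|_q\big\|_{L^1(\R^2)} .
\]
\end{thm}

The usual density argument then yields a differentiation theorem.

\begin{cor}
If $\Omega$ is as in Theorem \ref{ThmM} and $f\in L^1_{\mathrm{loc}}(\R^2)$, then for almost
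every $x$,
\[
\lim_{r\to0}\frac1{r^2}\int_{|y|<r}|\Omega(y)|\,|f(x-y)-f(x)|\,dy=0 .
\]
\end{cor}

\subsection{Estimates for rough singular integrals}

For even kernels, $L\log L$ cannot be replaced by a larger Orlicz class even in the $L^2$
theory \cite{WZ}. For odd kernels we obtain the following result.

\begin{thm}\label{ThmT}
Let $n=2$, $\alpha>\frac12$ and let $\Omega\in L(\log L)^\alpha$ be odd. Then, for
$f\in L^1\cap L^2$,
\[
\|T_\Omega f\|_{L^{1,\infty}(\R^2)}\le c_\alpha\|\Omega\|_{L(\log L)^\alpha}\|f\|_{L^1(\R^2)} .
\]
\end{thm}

Combining it with \cite{CR} we can treat general kernels.

\begin{cor}
Let $\Omega\in L^1(\Sph^1)$ have mean zero. If its even part belongs to $L\log L$ and its odd part
belongs to $L(\log L)^\alpha$ for some $\alpha>\frac12$, then $T_\Omega$ is of weak type $(1,1)$.
\end{cor}

\subsection{Quantitative estimates for bounded kernels}

Both theorems follow from the next one. In its setting the results of \cite{CR,Se} give a
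bound which is linear in $K$.

\begin{thm}\label{ThmQ}
Let $K\ge2$, $\|\Omega\|_{L^1(\Sph^1)}\le1$ and $\|\Omega\|_{L^\infty(\Sph^1)}\le2^K$. Then
\[
\big\|\overline{(M_\Omega)}_2\bm f\big\|_{L^{1,\infty}}\le cK^{1/3}(\log K)^{4/3}
\big\||\bm f|_2\big\|_{L^1}.
\]
If in addition $\Omega$ is odd, then for $f\in L^1\cap L^2$,
\[
\|T_\Omega f\|_{L^{1,\infty}}\le c(K\log K)^{1/2}\|f\|_{L^1}.
\]
\end{thm}

Let us explain where the gain comes from. In the classical argument, the first $K$ or so scales
above each Calder\'on--Zygmund square are estimated trivially in $L^1$. We arrange the
directions in about $K/m$ generations of intervals, so that the average of $|\Omega|$ grows by
$2^m$ from one generation to the next. After an affine change of variables, each interval
carries a kernel of relative size $2^m$. Treated separately, each generation would need about
$m$ trivial scales, and the total would again be $K$. We use instead a single stopping time
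$\tau(y,\theta)$, depending on the point $y$ and the direction $\theta$, which serves all the
generations at once. The trivial scales are then paid for only once, and what remains of each
generation satisfies an $L^2$ estimate which does not deteriorate with $m$
(Lemma \ref{LemKey}). We conclude by optimizing in $m$.

Several ingredients are taken from earlier work. The decomposition into frequency sectors, with
an $L^1$ error and an $L^2$ estimate that only uses the size of the kernel, is Seeger's
\cite{Se}; Lemmas \ref{LemSector} and \ref{LemFar} are planar versions of his estimates. The
use of $L^2$ bounds for the bad function goes back to C. Fefferman \cite{F}. Exceptional sets
made of eccentric rectangles selected by a stopping time appear in \cite{C} and in the work of
Seeger, Tao and J. Wright \cite{STW}. A. Stefanov \cite{Sf} treated certain sums of $H^1$ atoms
on the circle, a situation close to that of a single generation. The Rademacher--Menshov
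inequality was used for endpoint estimates by B. Krause and M. Lacey \cite{KL}.

\begin{rem}
We do not settle the case $\Omega\in L^1$, and we do not claim that the exponents $\frac13$ and
$\frac12$ are optimal. The proof is two-dimensional, because it uses that separated directions
have disjoint frequency sectors.
\end{rem}

The paper is organized as follows. Section \ref{SecPre} contains the notation, a model estimate
and three lemmas. The model estimate is proved in Section \ref{SecProof}, and the theorems are
deduced from it in Section \ref{SecMain}. The Appendix contains the proof of two standard $L^2$
estimates.

\section{Preliminaries}\label{SecPre}

\subsection{Notation and basic definitions}

Functions on $\R^2$ are allowed to take values in $\ell^2$. In that case $|f|$ is the $\ell^2$ norm
and linear operators act on each component. We write $\|\cdot\|_p$ for the $L^p$ norm with
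respect to Lebesgue measure, and $\widehat f(\xi)=\int f(x)e^{-ix\cdot\xi}dx$. Implicit constants
depend only on the fixed bump functions introduced below.

For $\theta\in[0,1]$ let $v_\theta=(1,\theta)$. Given $j\in\Z$ and $r>0$, a
\emph{$(j,\theta,r)$-parallelogram} is a translate of
\[
\{x:\ 0\le x_1<2^j,\ 0\le x_2-\theta x_1<2^jr\}.
\]
The corresponding $L^1$-normalized dilate of a function $\Psi$ on $\R^2$ is
\[
\Psi_j^{\theta,r}(x)=2^{-2j}r^{-1}\,\Psi\big(2^{-j}x_1,\ 2^{-j}r^{-1}(x_2-\theta x_1)\big).
\]
We put $\rho(x)=(1+|x|)^{-3}$.

We fix a smooth function $\psi$ supported in $\{\frac12\le|a|\le2\}$. We also fix a Schwartz
function $\varphi$ on $\R$ such that $\widehat\varphi=1$ on $[-1,1]$ and $\widehat\varphi=0$
outside $[-2,2]$. We define
\[
A_j^\theta f(x)=\int_\R2^{-j}\psi(2^{-j}a)f(x-av_\theta)\,da,\qquad
A_j^{\theta,r}f=(\psi\otimes\varphi)_j^{\theta,r}*f,\qquad A_j^{\theta,0}=A_j^\theta .
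\]
The multiplier of $A_j^{\theta,r}$ is
$\widehat\psi(2^j(\xi_1+\theta\xi_2))\,\widehat\varphi(2^jr\xi_2)$.

\subsection{A model estimate}

Let $\omega$ be a function on $\R$, vanishing outside $[0,1)$, such that
\begin{equation}\label{EqOmega}
\|\omega\|_1\le1,\qquad\|\omega\|_\infty\le2^K .
\end{equation}
Put $d\mu=|\omega|\,d\theta$ and $A_j=\int A_j^\theta\,\omega(\theta)\,d\theta$. Fix a finite set
$\cJ\subset\Z$. We consider two cases at the same time. For a sequence $Y=(Y_j)_{j\in\Z}$ of
$\ell^2$-valued functions, with components $Y_j^{(k)}$, we define:
\begin{align*}
&\text{Case (a), $\psi$ arbitrary:}&
\cN(Y)&=\Big(\sum_k\sup_{j\in\cJ}|Y_j^{(k)}|^2\Big)^{1/2},&
m&=\big\lceil K^{1/3}(\log K)^{4/3}\big\rceil.\\
&\text{Case (b), $\psi$ odd:}&
\cN(Y)&=\Big|\sum_{j\in\cJ}Y_j\Big|,&
m&=\big\lceil(K\log K)^{1/2}\big\rceil.
\end{align*}
In both cases $\cN$ is subadditive and $\cN(Y)\le\sum_j|Y_j|$.

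\begin{prop}\label{PropModel}
Let $K\geq 2$. In both cases, and uniformly in $\cJ$,
\[
\big\|\cN\big((A_jf)_j\big)\big\|_{L^{1,\infty}}\lesssim m\|f\|_1 .
\]
\end{prop}

Increasing $K$ if necessary, we assume from now on that $K$ is a large integer, so that
\begin{equation}\label{Eqm}
10\le m\le K,\qquad K^{10}\le2^m .
\end{equation}

\subsection{Sector multipliers}

Fix a smooth function $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in
$(-\frac32,\frac32)$. For an interval $I$ with center $c_I$, let $\Pi_I$ be the operator with
multiplier
\[
\chi\Big(\frac{-\xi_1/\xi_2-c_I}{|I|}\Big).
\]
This multiplier vanishes unless $-\xi_1/\xi_2\in3I$. Therefore, if a family of intervals satisfies
$\sum_L\one_{3L}\le B$, Plancherel's theorem gives
\begin{equation}\label{EqOrth}
\Big\|\sum_L\Pi_Lh_L\Big\|_2^2\le B\sum_L\|h_L\|_2^2 .
\end{equation}
For such a family and sequences $Y_L=(Y_{L,j})_j$, we deduce that
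\begin{equation}\label{EqOrthN}
\Big\|\cN\Big(\sum_L\Pi_LY_L\Big)\Big\|_2^2\le B\sum_L\Big\|\sum_j|Y_{L,j}|\Big\|_2^2 .
\end{equation}
Indeed, in case (b) we apply \eqref{EqOrth} to the sums over $j$. In case (a) we use
$\cN(Y)^2\le\sum_j|Y_j|^2$ and apply \eqref{EqOrth} for each $j$.

\begin{lem}\label{LemSector}
Let $\theta\in I$ and $0\le r'\le r\le|I|$. Then, for $f\in L^1\cap L^2$,
\[
\big\|(1-\Pi_I)(A_j^{\theta,r'}-A_j^{\theta,r})f\big\|_1\lesssim(r/|I|)^{1/2}\|f\|_1 .
\]
This remains true if $\varphi$ is replaced by any function with $\int\varphi=1$ and
$\int(1+|t|)|\varphi(t)|\,dt\lesssim1$.
\end{lem}

\begin{proof}
Let $\|\cdot\|_{\mathcal F}$ be the $L^1$ norm of the inverse Fourier transform. It is invariant
under linear changes of variables. Put $s=r/|I|$, which we may assume to be positive. In the
variables $\zeta_1=2^j(\xi_1+\theta\xi_2)$ and $\zeta_2=2^j|I|\xi_2$, the multiplier is
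$\sigma(\zeta)\widehat\nu(\zeta_2)$, where
\[
\sigma(\zeta)=\big(1-\chi(c-\zeta_1/\zeta_2)\big)\widehat\psi(\zeta_1),\qquad|c|\le\tfrac12 .
\]
Here $\nu$ is a measure on $\R$ with integral zero, total variation $O(1)$ and first absolute
moment $O(s)$. Choose $\beta\in C_c^\infty(\R\setminus\{0\})$ with $\sum_l\beta_l^2=1$, where
$\beta_l=\beta(2^{-l}\cdot)$. The properties of $\nu$ give
\[
\|\beta_l\widehat\nu\|_{\mathcal F}\lesssim\min(1,2^ls).
\]
The function $\beta_l(\zeta_2)\chi(c-\zeta_1/\zeta_2)$ is a dilate of a test function, so
$\|\beta_l(\zeta_2)\sigma\|_{\mathcal F}\lesssim1$. Moreover, $\beta_l(\zeta_2)\sigma$ is
supported where $|\zeta_1|\ge|\zeta_2|/2\gtrsim2^l$, and $\widehat\psi$ is a Schwartz function.
So for $l\ge0$, after dilating $\zeta_2$ by $2^l$, each of its Schwartz seminorms is $O(2^{-l})$.
Consequently
\[
\|\sigma\widehat\nu\|_{\mathcal F}\lesssim\sum_{l\in\Z}\min(1,2^{-l})\min(1,2^ls)
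\lesssim s^{1/2}.\qedhere
\]
\end{proof}

\subsection{Two $L^2$ estimates with a stopping time}

The following lemma is proved in the Appendix. Its constants do not depend on $\theta$ or $r$.

\begin{lem}\label{LemL2}
Let $F\in L^1\cap L^2$ and let $\kappa:\R^2\to\Z$ be measurable, with finite range. Assume that
for every $j\in\Z$ and every $(j,\theta,r)$-parallelogram $R$,
\begin{equation}\label{EqDensity}
\int_{R\cap\{\kappa\le j\}}|F|\le h|R| .
\end{equation}
Then
\begin{equation}\label{EqBumps}
\Big\|\sum_j\rho_j^{\theta,r}*\big(|F|\one_{\{\kappa=j\}}\big)\Big\|_2^2\lesssim h\|F\|_1 .
\end{equation}
Moreover, if $\Psi$ is a Schwartz function with integral zero and $(\epsilon_j)$ is a finitely
supported sequence with $|\epsilon_j|\le1$, then
\begin{equation}\label{EqStopped}
\Big\|\sum_j\epsilon_j\Psi_j^{\theta,r}*\big(F\one_{\{\kappa\le j\}}\big)\Big\|_2^2
\lesssim_\Psi h\|F\|_1 .
\end{equation}
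\end{lem}

\subsection{Generations of directions}

Let $M$ be the uncentered Hardy--Littlewood maximal operator on $\R$. For $i\ge1$ consider the
open set $O_i=\{M\omega>2^{im}\}$. By \eqref{EqOmega}, $|O_i|\le2\cdot2^{-im}$, and $O_i$ is empty
if $im\ge K$.

Put $\cW_0=\{[0,1)\}$. For $i\ge1$, let $\cW_i$ be the family of maximal dyadic intervals
$I\subset[0,1)$ with $5I\subset O_i$. It is a partition of $O_i\cap[0,1)$. We write
\[
\cW=\bigcup_{i\ge0}\cW_i,\qquad G=\lceil K/m\rceil,\qquad
\widetilde\mu(I)=2^{im}|I|\quad\text{for }I\in\cW_i .
\]
At most $G$ of the families $\cW_i$ are nonempty. By part (iii) below they are pairwise disjoint.

\begin{lem}\label{LemW}
The following statements hold.
\begin{enumerate}
\item[(i)] If $i\ge1$, $I\in\cW_i$ and $t\in3I$, then $|I|\le\dist(t,\R\setminus O_i)\le7|I|$.
\item[(ii)] We have $\mu(I)\lesssim\widetilde\mu(I)$ for $I\in\cW$. For each $i$,
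$\sum_{I\in\cW_i}\widetilde\mu(I)\le2$ and $\sum_{I\in\cW_i}\one_{3I}\lesssim1$.
\item[(iii)] If $I\in\cW_i$, $J\in\cW_{i'}$, $i<i'$ and $3I\cap3J\ne\emptyset$, then
$|J|\le2^{-(i'-i)m/2}|I|$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows from the maximality of $I$, and (ii) follows from (i) and the bound for $|O_i|$.
That bound also gives (iii) when $i=0$. For $i\geq1$ let $d_i(t)=\dist(t,\R\setminus O_i)$. By (i)
and $m\ge10$, it is enough to show that
\[
d_{i+1}(t)\le4\cdot2^{-m}d_i(t).
\]
Let $d=d_i(t)>0$ and pick $z\notin O_i$ with $|z-t|=d$. Suppose that an interval $U$ meets
$(t-d,t+d)$ and $\mu(U)>2^{(i+1)m}|U|$. Since $M\omega(z)\le2^{im}$, we have
$\mu(U)\le2^{im}(|U|+2d)$. Hence $|U|<d$ and $U\subset V=(t-2d,t+2d)$. The weak type $(1,1)$ of
$M$ now gives
\[
2d_{i+1}(t)\le|O_{i+1}\cap(t-d,t+d)|\le2\cdot2^{-(i+1)m}\mu(V)\le8\cdot2^{-m}d.\qedhere
\]
\end{proof}

\section{Proof of the model estimate}\label{SecProof}

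Each $A_j$ is bounded on $L^1$ and $\cJ$ is finite. So we may assume that $f$ has finitely many
nonzero components, each a finite linear combination of indicators of dyadic squares. Fix
$\lambda>0$ and put
\[
N=10K,\qquad\eta=\lambda/m .
\]
We will split $(A_jf)_j$ into a bounded number of sequences $Y$, each satisfying
\begin{equation}\label{EqGoal}
|\{\cN(Y)>\lambda\}|\lesssim\frac m\lambda\|f\|_1 .
\end{equation}
We call $Y$ \emph{negligible} if $Y=Y'+Y''$, where $\|\cN(Y')\|_1\lesssim\|f\|_1$ and
$\|\cN(Y'')\|_2^2\lesssim\lambda\|f\|_1$. Negligible sequences satisfy \eqref{EqGoal}.

\subsection{Calder\'on--Zygmund decomposition and large scales}

Let $f=g+b$, $b=\sum_Qb_Q$, be the Calder\'on--Zygmund decomposition at height $\lambda$. There are
finitely many squares $Q$, and
\[
\|g\|_2^2\lesssim\lambda\|f\|_1,\qquad\sum_Q|Q|\le\frac{\|f\|_1}\lambda,\qquad
\int b_Q=0,\qquad\|b_Q\|_1\lesssim\lambda|Q|,\qquad\|b\|_1\le2\|f\|_1 .
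\]
The one-dimensional maximal operator and the truncated Hilbert transforms are bounded on $L^2$.
Hence $\|\cN((A_j^\theta g)_j)\|_2\lesssim\|g\|_2$ uniformly in $\theta$, and $(A_jg)_j$ is
negligible. We may therefore assume that there is at least one square.

For $y\in Q$ define $\kappa(y)$ by $\ell(Q)=2^{\kappa(y)}$. Let $\kappa_0$ be the least of these
values, and put $\kappa=\kappa_0$ outside the squares. The functions
$A_j(b\one_{\{j\le\kappa\}})$ vanish outside $\bigcup_Q5Q$, so they satisfy \eqref{EqGoal}.

\begin{lem}\label{LemFar}
The sequence $\big(A_j(b\one_{\{j>\kappa+N\}})\big)_j$ is negligible.
\end{lem}

\begin{proof}
Fix $u>N$. Put $B_j=b\one_{\{\kappa+u=j\}}$ and $r=2^{-u/2}$. The gradient of the kernel of
$A_j^{\theta,r}$ has $L^1$ norm $O(2^{-j}/r)$. The cancellation of the $b_Q$ then gives
\[
\sum_j\|A_j^{\theta,r}B_j\|_1\lesssim2^{-u/2}\|b\|_1 .
\]
Divide $[0,1)$ into intervals $L$ of length $2^{-\lfloor u/4\rfloor}$, and set
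\[
Y_{L,j}=\int_L(A_j^\theta-A_j^{\theta,r})B_j\,\omega(\theta)\,d\theta .
\]
By Lemma \ref{LemSector}, $\sum_{L,j}\|(1-\Pi_L)Y_{L,j}\|_1\lesssim2^{-u/8}\|b\|_1$.

The kernel of $\int_LA_j^\theta\omega(\theta)\,d\theta$ is
$2^{-j}\psi(2^{-j}x_1)|x_1|^{-1}(\omega\one_L)(x_2/x_1)$. It is bounded by a multiple of
$2^K|L|\rho_j^{c_L,|L|}$. Since $r\le|L|$, this bound persists after convolution in $x_2$ with
the dilate of $\varphi$ at scale $2^jr$. Thus
\[
|Y_{L,j}|\lesssim2^K|L|\,\rho_j^{c_L,|L|}*|B_j| .
\]
The squares on which $\kappa+u\le j$ have side at most $2^j|L|$. So \eqref{EqDensity} holds with
$F=b$, the function $\kappa+u$, the parameters $(c_L,|L|)$, and $h\lesssim\lambda$. By
\eqref{EqOrthN} and \eqref{EqBumps},
\[
\Big\|\cN\Big(\sum_L\Pi_LY_L\Big)\Big\|_2^2\lesssim\sum_L2^{2K}|L|^2\lambda\|b\|_1
\lesssim2^{2K-u/4}\lambda\|f\|_1 .
\]
It remains to sum the $L^1$ norms and the $L^2$ norms over $u>10K$.
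\end{proof}

We are left with the $N$ scales $\kappa<j\le\kappa+N$.

\subsection{A stopping time in position and direction}

For $I\in\cW$ and $j\in\Z$, let $\cD_j^I$ be the family of parallelograms
\[
\{x:\ x_1\in U,\ x_2-c_Ix_1\in V\},
\]
where $U$ and $V$ are dyadic intervals with $|U|=2^j$ and $|V|=2^j|I|$. For fixed $I$, these
families are nested partitions of $\R^2$. If $R\in\cD_j^I$, we call $R\times I$ a \emph{box of
scale} $j$. We only consider scales $j\ge j_*:=\kappa_0-10m$. On $\R^2\times[0,1)$ we use the
measure
\[
d\nu(y,\theta)=|b(y)|\,dy\,d\mu(\theta).
\]
We make two selections of boxes.

\emph{First selection.} For all large $j$, every box of scale $j$ satisfies
$\nu(R\times I)\le\eta|R|$, because $\mu(I)\le2^K|I|$ and $|R|=2^{2j}|I|$. Starting from such a
scale, we examine the boxes in order of decreasing scale, enumerating the boxes of each scale
in any way. We select $R\times I$ if the part of it which is not covered by previously selected
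boxes has $\nu$-measure greater than $\eta|R|$. Let $\tau^*(y,\theta)$ be the largest scale of a
selected box containing $(y,\theta)$, and $\tau^*(y,\theta)=j_*-1$ if there is none. Then
\begin{equation}\label{EqP1}
\nu\big((R\times I)\cap\{\tau^*<j\}\big)\le\eta|R|\qquad(R\in\cD_j^I,\ j\ge j_*).
\end{equation}
Indeed, if the box was selected, the set on the left is empty. Otherwise that set lies in the part
of the box which was uncovered when the box was examined. The uncovered parts of the selected
boxes are pairwise disjoint. So the areas $|R|$ of the selected boxes add up to at most
$\|b\|_1/\eta$.

\emph{Second selection.} For each $I\in\cW$ we select $R\times I$ if $R$ is maximal among the
members of $\bigcup_{j\ge j_*}\cD_j^I$ for which
\[
\widetilde\mu(I)\int_R|b|>K\eta|R| .
\]
Let $\tau_I(y)$ be the scale of the parallelogram selected for $I$ which contains $y$, and
$\tau_I(y)=j_*-1$ if there is none. Then
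\begin{equation}\label{EqP2}
\int_{R\cap\{\tau_I<j\}}|b|\le\frac{K\eta}{\widetilde\mu(I)}|R|\qquad(R\in\cD_j^I,\ j\ge j_*).
\end{equation}
By Lemma \ref{LemW}(ii), the areas of these parallelograms add up to at most
\[
\sum_{I\in\cW}\frac{\widetilde\mu(I)\|b\|_1}{K\eta}\lesssim\frac{\|b\|_1}\eta .
\]

We now define
\[
\tau(y,\theta)=\max\Big\{\tau^*(y,\theta),\ \max_{I\in\cW,\ I\ni\theta}\tau_I(y)\Big\}.
\]
This function has finite range. Let $E$ be the union of the dilates $5R$ over all the boxes in both
selections. Then $|E|\lesssim\|b\|_1/\eta\lesssim m\|f\|_1/\lambda$.

In the integral
$\int A_j^\theta(b\one_{\{\kappa<j\le\kappa+N\}})\,\omega(\theta)\,d\theta$ we split the function on
which $A_j^\theta$ acts according to the value of $\tau(\cdot,\theta)$.

The part where $j\le\tau(y,\theta)$ vanishes outside $E$. In fact, in that case $(y,\theta)$ lies
in a selected box $R\times I$ of scale at least $j$, and so $y+av_\theta\in5R$ for
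$|a|\le2^{j+1}$.

The part where $\tau(y,\theta)<j\le\tau(y,\theta)+10m$ involves at most $10m$ values of $j$ for
each $(y,\theta)$. By Fubini's theorem its $L^1$ norms, summed over $j$, are $O(m\|b\|_1)$.

Both parts satisfy \eqref{EqGoal}. It remains to estimate
\begin{equation}\label{EqRest}
\int A_j^\theta b_{\theta,j}\,\omega(\theta)\,d\theta,\qquad
b_{\theta,j}=b\,\one_{\{\kappa<j\le\kappa+N\}}\one_{\{\tau(\cdot,\theta)<j-10m\}} .
\end{equation}
We note that
\begin{equation}\label{EqMass}
\sum_j|b_{\theta,j}|\le N|b| .
\end{equation}
The delay of $10m$ scales will be used through the following observation.

\begin{rem}\label{RemCover}
Let $\theta\in I$ and $r\ge2^{-10m}|I|$. Suppose that $H\ge0$ satisfies $\int_RH\le h|R|$ for all
$R\in\cD_{j-10m}^I$. Then $\int_PH\lesssim h|P|$ for every $(j,\theta,r)$-parallelogram $P$.
Indeed, on each such $R$ the function $x_1$ varies by at most $2^j$, and $x_2-\theta x_1$ varies by
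at most $2\cdot2^{j-10m}|I|\le2\cdot2^jr$. So the $R$ which meet $P$ are contained in $5P$.
\end{rem}

\subsection{The key lemma}

The next estimate allows any eccentricity between $1$ and $2^{10m}/|I|$, with a constant which is
independent of $m$.

\begin{lem}\label{LemKey}
Let $I\in\cW$. Let $r:I\to[2^{-10m}|I|,1]$ and $S\subset\R^2$ be measurable, and put
\[
Z_j=\int_IA_j^{\theta,r(\theta)}(\one_Sb_{\theta,j})\,\omega(\theta)\,d\theta .
\]
If $(\epsilon_j)$ is finitely supported and $|\epsilon_j|\le1$, then
\begin{equation}\label{EqKeya}
\Big\|\sum_j\epsilon_j(Z_j-Z_{j+1})\Big\|_2^2\lesssim\eta(\log K)^2\mu(I)\|\one_Sb\|_1 .
\end{equation}
If $\psi$ is odd, we also have
\begin{equation}\label{EqKeyb}
\Big\|\sum_j\epsilon_jZ_j\Big\|_2^2\lesssim\eta(\log K)^2\mu(I)\|\one_Sb\|_1 .
\end{equation}
\end{lem}

\begin{proof}
We may assume that $\mu(I)>0$. The bound \eqref{EqP1} holds only on average over $\theta\in I$,
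and we first turn it into a bound for each $\theta$. For $\theta\in I$ let
\[
\Gamma(y,\theta)=\mu\big(\{\theta'\in I:\ \tau^*(y,\theta')\le\tau^*(y,\theta)\}\big).
\]
Put $\Lambda=\lceil\log_2K\rceil$ and divide $\R^2\times I$ into the sets
\[
E_l=\{2^{-l-1}\mu(I)<\Gamma\le2^{-l}\mu(I)\}\quad(0\le l<\Lambda),\qquad
E_\Lambda=\{\Gamma\le2^{-\Lambda}\mu(I)\}.
\]
For fixed $y$, the function $\Gamma(y,\cdot)$ is the distribution function of $\tau^*(y,\cdot)$
evaluated at $\tau^*(y,\cdot)$. Therefore
\begin{equation}\label{EqClassMass}
\mu\big(\{\theta\in I:(y,\theta)\in E_l\}\big)\le2^{-l}\mu(I)\qquad(0\le l\le\Lambda).
\end{equation}
Let $F_{\theta,l}(y)=\one_S(y)b(y)\one_{E_l}(y,\theta)$. We claim that for $\theta\in I$,
$j\ge j_*$ and $R\in\cD_j^I$,
\begin{equation}\label{EqClassDensity}
\int_{R\cap\{\tau(\cdot,\theta)<j\}}|F_{\theta,l}|\lesssim h_l|R|,\qquad
h_l=\frac{2^l\eta}{\mu(I)} .
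\end{equation}
If $\tau(y,\theta)<j$, then $\Gamma(y,\theta)\le\mu(\{\theta'\in I:\tau^*(y,\theta')<j\})$. So
\eqref{EqP1} gives
\[
\int_{R\cap\{\tau(\cdot,\theta)<j\}}|b(y)|\,\Gamma(y,\theta)\,dy\le\eta|R|,
\]
which proves the claim for $l<\Lambda$. For $l=\Lambda$ it follows from \eqref{EqP2}, since
$K\le2^\Lambda$ and $\mu(I)\lesssim\widetilde\mu(I)$.

Now fix $\theta\in I$ and $l$, and define
\[
\kappa_1=1+\max\{\kappa,\ \tau(\cdot,\theta)+10m\},\qquad\kappa_2=\max\{\kappa_1,\ \kappa+N+1\}.
\]
Then $b_{\theta,j}=b\,(\one_{\{\kappa_1\le j\}}-\one_{\{\kappa_2\le j\}})$. Let $\kappa'$ be either
$\kappa_1$ or $\kappa_2$. The set $\{\kappa'\le j\}$ is contained in
$\{\tau(\cdot,\theta)<j-10m\}$, and it is empty unless $j-10m\ge j_*$. By
\eqref{EqClassDensity} at the scale $j-10m$ and Remark \ref{RemCover}, the hypothesis
\eqref{EqDensity} holds for $F=F_{\theta,l}$, the function $\kappa'$, the parameters
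$(\theta,r(\theta))$, and $h\lesssim h_l$.

Write $\Psi_j=(\psi\otimes\varphi)_j^{\theta,r(\theta)}$. If $\psi$ is odd, then
$\psi\otimes\varphi$ has integral zero, and \eqref{EqStopped} applies to
$\sum_j\epsilon_j\Psi_j*(F\one_{\{\kappa'\le j\}})$. For general $\psi$ we write
\[
\Psi_j*(F\one_{\{\kappa'\le j\}})-\Psi_{j+1}*(F\one_{\{\kappa'\le j+1\}})
=(\Psi_j-\Psi_{j+1})*(F\one_{\{\kappa'\le j\}})-\Psi_{j+1}*(F\one_{\{\kappa'=j+1\}}).
\]
The kernels $\Psi_j-\Psi_{j+1}$ are dilates of a fixed Schwartz function with integral zero. So we
can apply \eqref{EqStopped} to the first term and \eqref{EqBumps} to the second.

Thus the sum in \eqref{EqKeya}, or in \eqref{EqKeyb}, has the form
\[
\sum_{l=0}^\Lambda\int_IU_{\theta,l}\,\omega(\theta)\,d\theta,\qquad\text{with}\quad
\|U_{\theta,l}\|_2^2\lesssim h_l\|F_{\theta,l}\|_1 .
\]
By the Cauchy--Schwarz inequality and \eqref{EqClassMass},
\[
\Big\|\int_IU_{\theta,l}\,\omega(\theta)\,d\theta\Big\|_2^2
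\lesssim\mu(I)h_l\int_I\|F_{\theta,l}\|_1\,d\mu(\theta)\le\eta\,\mu(I)\|\one_Sb\|_1 .
\]
The triangle inequality in $l$ ends the proof.
\end{proof}

\subsection{A frequency decomposition adapted to the generations}

Let $I\in\cW_i$ and $\theta\in I$. If $\theta\in O_{i+1}$, denote by $J(\theta)$ the interval of
$\cW_{i+1}$ which contains $\theta$. We define three widths
$r_I^-(\theta)\le r_I(\theta)\le r_I^+$ by
\[
r_I^+=2^{-2m}|I|,\qquad
r_I^-(\theta)=\begin{cases}2^{-2m}|J(\theta)|&\text{if }\theta\in O_{i+1},\\
0&\text{otherwise,}\end{cases}\qquad
r_I(\theta)=\max\{r_I^-(\theta),\ 2^{-10m}|I|\}.
\]
Since $r_I^-(\theta)=r^+_{J(\theta)}$ when $\theta\in O_{i+1}$, we have the telescoping identity
\[
A_j^\theta=A_j^{\theta,2^{-2m}}
+\sum_{I\in\cW,\ I\ni\theta}\big(A_j^{\theta,r_I(\theta)}-A_j^{\theta,r_I^+}\big)
+\sum_{I\in\cW,\ I\ni\theta}\big(A_j^{\theta,r_I^-(\theta)}-A_j^{\theta,r_I(\theta)}\big).
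\]
Accordingly, \eqref{EqRest} is equal to $X_j+\sum_IY_{I,j}+\sum_IH_{I,j}$, where
\begin{align*}
X_j&=\int A_j^{\theta,2^{-2m}}b_{\theta,j}\,\omega(\theta)\,d\theta,\\
Y_{I,j}&=\int_I\big(A_j^{\theta,r_I(\theta)}-A_j^{\theta,r_I^+}\big)b_{\theta,j}\,\omega(\theta)\,d\theta,\\
H_{I,j}&=\int_{I^*}\big(A_j^{\theta,r_I^-(\theta)}-A_j^{\theta,2^{-10m}|I|}\big)b_{\theta,j}\,
\omega(\theta)\,d\theta,
\end{align*}
and $I^*=\{\theta\in I:r_I^-(\theta)<2^{-10m}|I|\}$.

We will meet several errors bounded in $L^1$ by a multiple of
$2^{-m}\sum_{I}\sum_j\int_I\|b_{\theta,j}\|_1\,d\mu(\theta)$. By \eqref{EqMass} and \eqref{Eqm},
\begin{equation}\label{EqError}
2^{-m}\sum_{I\in\cW}\sum_j\int_I\|b_{\theta,j}\|_1\,d\mu(\theta)\le2^{-m}GN\|b\|_1\lesssim\|f\|_1 ,
\end{equation}
so these errors are negligible.

\subsection{The high frequency terms}

\begin{lem}\label{LemHigh}
The sequence $\big(\sum_{I\in\cW}H_{I,j}\big)_j$ is negligible.
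\end{lem}

\begin{proof}
Let $\varphi^*=c\,\varphi\one_{[-2^m,2^m]}$, with $c$ chosen so that $\int\varphi^*=1$. Then
$\|\varphi-\varphi^*\|_1\lesssim2^{-m}$. By \eqref{EqError} we may replace $\varphi$ by
$\varphi^*$ in the definition of $H_{I,j}$, and we do so for the rest of this proof.

Divide each $I\in\cW$ into intervals $L$ of length $2^{-8m}|I|$. Let $H_{I,L,j}$ be the part of
$H_{I,j}$ which corresponds to $\theta\in L\cap I^*$. Since $2^{-10m}|I|=2^{-2m}|L|$, Lemma
\ref{LemSector} and \eqref{EqError} show that the sum of the terms $(1-\Pi_L)H_{I,L,j}$ is
negligible. We now estimate the sum of the terms $\Pi_LH_{I,L,j}$.

Let $I\in\cW_i$. For $\theta\in I$, the function $b_{\theta,j}$ vanishes outside
\[
S_j=\{\kappa<j\le\kappa+N\}\cap\{\tau_I<j-10m\}.
\]
We claim that
\begin{equation}\label{EqHighKernel}
|H_{I,L,j}|\lesssim2^{(i+3)m}|L|\ \rho_j^{c_L,|L|}*(|b|\one_{S_j}).
\end{equation}
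Take absolute values of the kernels and integrate in $d\mu(\theta)$ over $L\cap I^*$. The resulting
kernel is supported where $2^{j-1}\le|x_1|\le2^{j+1}$ and $|x_2-c_Lx_1|\lesssim2^j|L|$. So it is
enough to bound it by a multiple of $2^{-2j}2^{(i+3)m}$. Put $t=x_2/x_1$. There are three
contributions.
\begin{enumerate}
\item The operators $A_j^{\theta,0}$, with $\theta\notin O_{i+1}$. They contribute
$O(2^{-2j}|\omega(t)|\one_{\R\setminus O_{i+1}}(t))$, which is $O(2^{-2j}2^{(i+1)m})$ almost
everywhere.
\item The operators $A_j^{\theta,2^{-2m}|J|}$, with $\theta\in J\in\cW_{i+1}$. Their kernels vanish
unless $|t-\theta|\le2\cdot2^{-m}|J|$, which implies $t\in3J$. By Lemma \ref{LemW}(ii) this
happens for $O(1)$ intervals $J$. Each of them contributes at most a multiple of
$2^{-2j}2^{2m}\mu(J)/|J|\lesssim2^{-2j}2^{(i+3)m}$.
\item The operators $A_j^{\theta,r}$, with $r=2^{-10m}|I|$. They contribute at most a multiple of
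\[
2^{-2j}r^{-1}\mu\big(\{\theta\in I^*:|\theta-t|\le2^{m+1}r\}\big).
\]
By Lemma \ref{LemW}(i), every $\theta\in I^*$ is within distance $7\cdot2^{2m}r$ of a point where
$M\omega\le2^{(i+1)m}$. So the measure in this expression is $O(2^{(i+3)m}r)$.
\end{enumerate}
This proves \eqref{EqHighKernel}.

For $1\le u\le N$ put $F_u=b\one_{\{\tau_I<\kappa+u-10m\}}$. Then
$|b|\one_{S_j}=\sum_{u=1}^N|F_u|\one_{\{\kappa+u=j\}}$. By \eqref{EqP2} and Remark
\ref{RemCover}, the hypothesis \eqref{EqDensity} holds for $F_u$, the function $\kappa+u$, the
parameters $(c_L,|L|)$, and $h\lesssim K\eta/\widetilde\mu(I)$. Hence \eqref{EqBumps} gives
\[
\sum_{L\subset I}\Big\|\sum_j|H_{I,L,j}|\Big\|_2^2
\lesssim N^22^{2(i+3)m}\cdot2^{-8m}|I|^2\cdot\frac{K\eta}{\widetilde\mu(I)}\|b\|_1
=2^{-2m}N^2K\eta\,\widetilde\mu(I)\|b\|_1 .
\]
By Lemma \ref{LemW}(ii), $\sum_I\sum_{L\subset I}\one_{3L}\lesssim G$ and
$\sum_I\widetilde\mu(I)\le2G$. Using \eqref{EqOrthN} and \eqref{Eqm}, we conclude that
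\[
\Big\|\cN\Big(\sum_{I}\sum_{L\subset I}\Pi_LH_{I,L}\Big)\Big\|_2^2
\lesssim2^{-2m}G^2N^2K\eta\|b\|_1\lesssim\lambda\|f\|_1 .\qedhere
\]
\end{proof}

Since $r_I^+=2^{-2m}|I|$, Lemma \ref{LemSector} and \eqref{EqError} also show that
$\sum_I(1-\Pi_I)Y_{I,j}$ is negligible. It only remains to prove \eqref{EqGoal} for
\[
W_j=X_j+\sum_{I\in\cW}\Pi_IY_{I,j}.
\]
We will use that $\sum_{I\in\cW}\mu(I)\le G$. We also note that Lemma \ref{LemKey} applies to
$X_j$, with $I=[0,1)$, and to each of the two terms which form $Y_{I,j}$.

\subsection{End of the proof in case (b)}

By Lemma \ref{LemW}(ii), $\sum_{I\in\cW}\one_{3I}\lesssim G$. So \eqref{EqOrth} and
\eqref{EqKeyb}, with $\epsilon_j=\one_\cJ(j)$, give
\[
\|\cN(W)\|_2^2\lesssim\Big\|\sum_{j\in\cJ}X_j\Big\|_2^2
+G\sum_{I\in\cW}\Big\|\sum_{j\in\cJ}Y_{I,j}\Big\|_2^2\lesssim G^2\eta(\log K)^2\|f\|_1 .
\]
By Chebyshev's inequality and the choice of $m$,
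\[
|\{\cN(W)>\lambda\}|\lesssim\frac{K^2(\log K)^2}{m^3}\,\frac{\|f\|_1}\lambda
\le\frac m\lambda\|f\|_1 .
\]

\subsection{End of the proof in case (a)}

In this case we can also use orthogonality between different generations. For $p\in\Z$ let
\[
S_p=\{pN\le\kappa<(p+1)N\}.
\]
Define $W_j^p$, $X_j^p$ and $Y_{I,j}^p$ by replacing $b_{\theta,j}$ with $\one_{S_p}b_{\theta,j}$.
Then $W_j=\sum_pW_j^p$, and $W_j^p=0$ unless $pN<j<(p+2)N$. For each $j$ at most two values of $p$
contribute, so
\begin{equation}\label{EqWindows}
\cN(W)^2\le2\sum_p\cN(W^p)^2 .
\end{equation}

By the choice of $\varphi$, the Fourier transform of $\Pi_IY_{I,j}^p$ vanishes at $\xi$ unless
\[
-\xi_1/\xi_2\in3I\qquad\text{and}\qquad2^{2m}\le2^j|\xi_2||I|\le2^{10m+1}.
\]
Fix $j$ and $\xi$. By Lemma \ref{LemW}(iii), the intervals $I$ with these two properties belong to
$O(1)$ generations. By Lemma \ref{LemW}(ii), there are $O(1)$ of them in each generation.
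Consequently, for any $j$ and $j'$,
\begin{equation}\label{EqGenOrth}
\|W_j^p-W_{j'}^p\|_2^2\lesssim\|X_j^p-X_{j'}^p\|_2^2+\sum_{I\in\cW}\|Y_{I,j}^p-Y_{I,j'}^p\|_2^2 .
\end{equation}
Let $j_0<j_1<\dots<j_s$ be integers. In \eqref{EqKeya} take $\epsilon_j$ equal to a constant sign
on each interval $[j_l,j_{l+1})$ and zero elsewhere, and average over the signs. Together with
\eqref{EqGenOrth} this yields
\begin{equation}\label{EqVariation}
\sum_l\|W_{j_l}^p-W_{j_{l+1}}^p\|_2^2\lesssim G\eta(\log K)^2\|\one_{S_p}b\|_1 .
\end{equation}

We finish with the Rademacher--Menshov argument. Choose $d$ with $2N\le2^d<4N$. Every initial
segment of $[0,2^d)$ is a disjoint union of dyadic intervals of different lengths. So, if
$a_0=0$,
\[
\max_{0\le j\le2^d}|a_j|^2\le(d+1)\sum_{e=0}^d\ \sum_{0\le l<2^{d-e}}|a_{(l+1)2^e}-a_{l2^e}|^2 .
\]
Apply this to each component of $a_j=W^p_{pN+j}(x)$, sum over the components, and integrate in
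$x$. By \eqref{EqVariation},
\[
\|\cN(W^p)\|_2^2\lesssim G\eta(\log K)^4\|\one_{S_p}b\|_1 .
\]
Now \eqref{EqWindows}, Chebyshev's inequality and the choice of $m$ give
\[
|\{\cN(W)>\lambda\}|\lesssim\frac{K(\log K)^4}{m^2}\,\frac{\|f\|_1}\lambda
\le\frac m\lambda\|f\|_1 .
\]
This ends the proof of Proposition \ref{PropModel}. \qed

\section{Proofs of the main results}\label{SecMain}

\subsection{Proof of Theorem \ref{ThmQ}}

Up to a null set, the plane is the union of four images of the double sector
$\{av_\theta:a\in\R,\ 0\le\theta<1\}$ under symmetries of the square. So we may assume that
$\Omega$ is supported in this sector. There we have $dy=|a|\,da\,d\theta$, and $d\theta$ is
comparable to arc length.

For the maximal operator choose $\psi\ge0$ with $\psi\ge1$ on $\{\frac23\le|a|\le\frac43\}$, and let
\[
\omega(\theta)=|\Omega(v_\theta)|+|\Omega(-v_\theta)|,\qquad0\le\theta<1 .
\]
Splitting the disc $\{|y|<r\}$ dyadically in $|a|$, we get
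$M_\Omega f_k\lesssim\sup_jA_j|f_k|$. A fixed multiple of $\omega$ satisfies \eqref{EqOmega}. The
first estimate follows from case (a) of Proposition \ref{PropModel} and monotone convergence.

For the singular integral choose $\psi$ odd with $\sum_j2^{-j}\psi(2^{-j}a)=1/a$ for $a\ne0$, and let
\[
\omega(\theta)=\frac{\Omega(v_\theta)}{1+\theta^2},\qquad0\le\theta<1 .
\]
Since $\Omega$ is odd, for $f\in C_c^\infty$ we have
$T_\Omega f=\lim_{s\to\infty}\sum_{|j|\le s}A_jf$ pointwise. The second estimate follows for such
$f$ from case (b) and Fatou's lemma. It extends to $L^1\cap L^2$ because $T_\Omega$ is bounded on
$L^2$. \qed

\subsection{Proofs of Theorems \ref{ThmM} and \ref{ThmT}}

Assume that $\|\Omega\|_{L(\log L)^\alpha}=1$. Write $\Omega=\sum_{l\ge0}\Omega_l$, where
\[
\Omega_0=\Omega\one_{\{|\Omega|\le2\}},\qquad
\Omega_l=\Omega\one_{\{2^{2^{l-1}}<|\Omega|\le2^{2^l}\}}\quad(l\ge1).
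\]
If $\Omega$ is odd, so is each $\Omega_l$. Put $a_l=\|\Omega_l\|_1+2^{-2^l}$. Then
$a_l\lesssim_\alpha2^{-\alpha l}$, and $\Omega_l/a_l$ satisfies the hypotheses of Theorem
\ref{ThmQ} with $K=2^{l+1}$. So the weak type constants of $\overline{(M_{\Omega_l})}_2$ and of
$T_{\Omega_l}$ are at most a multiple of
\[
2^{-(\alpha-1/3)l}(l+1)^{4/3}\qquad\text{and}\qquad2^{-(\alpha-1/2)l}(l+1)^{1/2},
\]
respectively. We have $\overline{(M_\Omega)}_2\bm f\le\sum_l\overline{(M_{\Omega_l})}_2\bm f$, and
$T_\Omega f=\sum_lT_{\Omega_l}f$ in $L^2$ by the method of rotations. Splitting the level $\lambda$
into parts proportional to $(l+1)^{-2}$ shows that
\[
\Big\|\sum_l|h_l|\Big\|_{L^{1,\infty}}\lesssim\sum_l(l+1)^2\|h_l\|_{L^{1,\infty}} .
\]
This proves Theorem \ref{ThmT}, and also Theorem \ref{ThmM} for $q=2$ and for scalar functions.

Finally let $q>2$. Put $F=|\bm f|_q$ and $g_k=F^{1-q/2}|f_k|^{q/2}$, with $g_k=0$ where $F=0$. Then
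$|\bm g|_2=F$ and $|f_k|=g_k^{2/q}F^{1-2/q}$. By H\"older's inequality,
\[
\overline{(M_\Omega)}_q\bm f\le\big(\overline{(M_\Omega)}_2\bm g\big)^{2/q}(M_\Omega F)^{1-2/q}
\le\overline{(M_\Omega)}_2\bm g+M_\Omega F,
\]
and the result follows from the cases already proved. \qed

\appendix
\section{Unweighted $L^2$ estimates}

In this appendix we prove Lemma \ref{LemL2}. By a linear change of variables we may assume that
$\theta=0$ and $r=1$, so the parallelograms are squares. We omit these two indices and write
$F_k=F\one_{\{\kappa=k\}}$.

\subsection{Proof of \eqref{EqBumps}}

Covering the plane by squares of side $2^k$ and using \eqref{EqDensity}, we obtain
$\|\rho_k*(|F|\one_{\{\kappa\le k\}})\|_\infty\lesssim h$. We also have
$\rho_k*\rho_l\lesssim\rho_k$ for $l\le k$. Therefore
\[
\Big\|\sum_k\rho_k*|F_k|\Big\|_2^2\le2\sum_k\sum_{l\le k}\int|F_k|\,(\rho_k*\rho_l*|F_l|)
\lesssim\sum_k\int|F_k|\ \rho_k*\big(|F|\one_{\{\kappa\le k\}}\big)\lesssim h\|F\|_1 .
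\]

\subsection{Proof of \eqref{EqStopped}}

Let $\Phi$ be a Schwartz function with integral one, and put $\widetilde F=\sum_k\Phi_k*F_k$. By
\eqref{EqBumps}, $\|\widetilde F\|_2^2\lesssim h\|F\|_1$. Since $\Psi$ has integral zero,
$\sum_j|\widehat\Psi(2^j\xi)|\lesssim1$. Hence
\[
\Big\|\sum_j\epsilon_j\Psi_j*\widetilde F\Big\|_2^2\lesssim h\|F\|_1 .
\]
The difference between the sum in \eqref{EqStopped} and this one is $\sum_kD_k*F_k$, where
\[
D_k=\sum_{j\ge k}\epsilon_j(\Psi_j-\Psi_j*\Phi_k)-\sum_{j<k}\epsilon_j\Psi_j*\Phi_k .
\]
The mean value theorem, together with $\int\Phi=1$ and $\int\Psi=0$, gives
\[
|\Psi_j-\Psi_j*\Phi_k|\lesssim2^{k-j}\rho_j\quad(j\ge k),\qquad
|\Psi_j*\Phi_k|\lesssim2^{j-k}\rho_k\quad(j<k).
\]
Thus $|D_k|\lesssim\sum_{u\ge0}2^{-u}\rho_{k+u}$. For each $u\ge0$, the hypothesis
\eqref{EqDensity} also holds with $\kappa+u$ in place of $\kappa$. So by \eqref{EqBumps},
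\[
\Big\|\sum_kD_k*F_k\Big\|_2\lesssim\sum_{u\ge0}2^{-u}\Big\|\sum_k\rho_{k+u}*|F_k|\Big\|_2
\lesssim(h\|F\|_1)^{1/2},
\]
which ends the proof. \qed

\end{document}
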